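# Planar critical branching random walks at their most occupied sites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a critical branching random walk on $\mathbb Z^2$, with offspring variance $\sigma^2$ and step covariance $\Gamma$, conditioned to survive $n$ generations. We study the largest number $V_n$ of particles which share a site in generation $n$. Lalley and Zheng showed in 2011 that its order lies between $\log n$ and $(\log n)^2$. We prove that $V_n/(\log n)^2$ converges in probability to $\sigma^2/(8\pi\sqrt{\det\Gamma})$, under a stretched exponential moment condition which is necessary and sufficient. We also count the sites carrying a given fraction of the maximum and describe their genealogy. The proof uses, in logarithmic time, the backbone of a Feller diffusion conditioned to grow quadratically.

As a by-product, we obtain for planar super-Brownian motion the exact asymptotics of the heaviest small ball and the Hausdorff dimension of the thick points.

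## 1. Introduction

### 1.1. The maximal occupancy problem

In a critical branching random walk, each particle is replaced at each generation by a random number of children, distributed as $\xi$ with $\mathbb E[\xi]=1$. Each child makes an independent step with law $p$. Starting from one particle, let $Z_n(x)$ be the number of particles of generation $n$ at site $x$, and set:
$$V_n=\max_x Z_n(x).$$
Given survival, generation $n$ has about $n$ particles in a region of diameter about $\sqrt n$, so the plane is the critical dimension.

In [13], for the lazy nearest neighbour walk and offspring with an exponential tail, Lalley and Zheng prove that $V_n$ is of order $\log n$ in dimensions $d\ge3$. For $d=2$ they get a lower bound of order $\log n$ and an upper bound of order $(\log n)^2$. To our knowledge, these are still the best bounds. The question is a branching counterpart of the Erdős–Taylor problem on the most visited site of the planar random walk, solved in [7]. We close the gap and identify the constant.

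Throughout, $\xi$ has mean $1$ and variance $\sigma^2\in(0,\infty)$. The law $p$ on $\mathbb Z^2$ is centered with finite covariance matrix $\Gamma$, and its walk is irreducible and aperiodic. We set:
$$\kappa=\frac{\sigma^2}{8\pi\sqrt{\det\Gamma}}.\tag{1.1}$$
For the model of [13], $\kappa=5\sigma^2/(16\pi)$.

### 1.2. Feller diffusion in logarithmic time

Abraham, Delmas and He [1] condition the Feller diffusion $\mathrm dY=\sqrt{2\kappa Y}\,\mathrm dB$ to be large at a late time. In their moderate regime, the value at time $t$ is about $a\kappa t^2$. The limit is then the Doob transform by a harmonic function found by Overbeck [15]:
$$(s,y)\mapsto \mathrm e^{-as}\sum_{k\ge1}\frac{(a/\kappa)^{k-1}y^k}{k!\,(k-1)!}.$$
They show that the $k$-th term corresponds to a backbone with $k$ lines at time $s$, decorated with unconditioned trees, and that new lines arrive at Poisson rate $a$. Quadratic growth is thus produced by linearly many lines, at the price $\mathrm e^{-as}$.

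This is the idea we borrow. Fix a site $z$ and consider, in generation $n-m$, the density of particles at distance of order $\sqrt m$ from $z$. As a function of $s=\log(n/m)$, this density behaves like $Y$, a fact which goes back to [9, 8, 12]. At time $s$ there are about $\mathrm e^s$ regions to choose from. One therefore expects backbones of every rate $a<1$, none of rate $a>1$, and a maximal occupancy $\kappa(\log n)^2$.

This is only a heuristic. The Feller approximation concerns typical fluctuations, whereas we need events of polynomially small probability at many correlated sites. We shall cut the population into independent groups and grow a bounded piece of backbone in each, so that a weak limit theorem suffices.

### 1.3. Thick sites

Let $\mathbb P^{(n)}$ be the law of the process conditioned on $Z_n\neq0$. For $a>0$, the set of $a$-thick sites is:
$$\Theta_n(a)=\{z\in\mathbb Z^2:\ Z_n(z)\ge a\kappa(\log n)^2\}.$$
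With $p_*=\max_xp(x)$, we consider the condition:
$$\mathbb E\big[\mathrm e^{q\sqrt\xi}\big]<\infty\quad\text{for all } q<q_c:=\sqrt{p_*/\kappa}.\tag{1.2}$$

**Theorem 1.1** (The most occupied site). *Under $\mathbb P^{(n)}$, we have*
$$\frac{V_n}{(\log n)^2}\longrightarrow\kappa\quad\text{in probability}$$
*if and only if (1.2) holds. Even without (1.2), $\mathbb P^{(n)}(V_n\ge a\kappa(\log n)^2)\to1$ for every $a<1$.*

**Theorem 1.2** (Number of thick sites). *Let $a\in(0,1)$ and assume (1.2). Under $\mathbb P^{(n)}$, we have $\log|\Theta_n(a)|/\log n\to1-a$ in probability. The lower bound holds without (1.2).*

There are thus two regimes for the offspring law.

- **Backbone regime:** (1.2) holds. The maximum depends on $\xi$ only through its variance.
- **Large family regime:** (1.2) fails. Along a subsequence, a single family of the last generation exceeds what any backbone achieves, see Proposition 3.2.

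The next result shows that the linear growth of the backbone of [1] is visible in the genealogy of a thick site. Mark each particle of generation $n$ independently with probability $1/(\kappa\log n)$. For $t\in(0,1)$, let $S_n(z,t)$ be the number of particles of generation $n-\lfloor n^{1-t}\rfloor$ with a marked descendant at $z$.

**Theorem 1.3** (Backbone of a thick site). *Assume that $\xi$ has a finite exponential moment. Let $z_n$ be uniform on $\Theta_n(a)$ if $a\in(0,1)$, and a most occupied site if $a=1$. For every $t\in(0,1)$, under $\mathbb P^{(n)}$, we have $S_n(z_n,t)/\log n\to at$ in probability.*

The closest work is that of Berestycki, Hutchcroft and Jego [5]. They study thick points for the total occupation of a critical branching process in dimension $4$, which is the critical dimension for that question. A Poisson number of excursions also appears at the thick points of planar Brownian motion, see [4, 2].

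### 1.4. Thick points of planar super-Brownian motion

Let $X$ be the super-Brownian motion in $\mathbb R^2$ with generator $\frac12\Delta$ and branching mechanism $\beta u^2$, started from a non-zero finite measure with compact support. An upper bound of order $r^2(\log r)^2$ for the mass of balls of radius $r$ is due to Barlow, Evans and Perkins [3]. Blath and Mörters [6] study the thick points in dimensions $d\ge3$. We obtain the following in the plane. Other fixed times follow by scaling.

**Theorem 1.4** (Thick points). *Almost surely on $\{X_1\neq0\}$:*
$$\lim_{r\to0}\ \sup_{z\in\mathbb R^2}\frac{X_1(B(z,r))}{r^2(\log r)^2}=\beta.$$
*For $a\in(0,1)$, almost surely on $\{X_1\neq0\}$, the set*
$$\Big\{z:\ \liminf_{r\to0}\frac{X_1(B(z,r))}{r^2(\log r)^2}\ge a\beta\Big\}$$
*has Hausdorff dimension $2-2a$. The same holds with $\limsup$ in place of $\liminf$.*

### 1.5. Outline of the paper

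Section 2 contains the notations and the only analytic estimate of the paper. We deduce the upper bounds and the necessity of (1.2) in Section 3. In Section 4 we grow the backbones and complete the proofs of Theorems 1.1 and 1.2. Theorems 1.3 and 1.4 are proved in Sections 5 and 6. An index of notation closes the paper.

## 2. General critical branching random walk

### 2.1. Notations

We set $L=\log n$ and $\beta=\sigma^2/2$, and we let $f$ be the generating function of $\xi$. We view $Z_k$ as a point measure with total mass $|Z_k|$. We write $\mathbb P_\mu$ for the law started from the configuration $\mu$, and $\mathbb P_x$ when $\mu=\delta_x$. The letters $c$ and $C$ denote positive constants which may change from line to line.

Let $p_k$ be the law of the walk after $k$ steps, and $Pw(x)=\sum_yp(y)w(x+y)$. Let $g$ be the centered Gaussian density with covariance $\Gamma$, so that $\kappa=\beta\int g^2$. The local limit theorem [17, Section 7] states:
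$$\lim_{k\to\infty}\sup_x\big|k\,p_k(x)-g(x/\sqrt k)\big|=0.\tag{2.1}$$
In particular $\|p_k\|_\infty\le C/k$.

By the theorems of Kolmogorov and Yaglom [10], $n\mathbb P_0(Z_n\ne0)\to1/\beta$, and $|Z_n|/n$ converges in law under $\mathbb P^{(n)}$ to an exponential variable.

**Lemma 2.1** (Independent trials). *Let $\varepsilon>0$, and let $n_1\le n$ with $n_1/n\to1$. Attach to each particle of generation $n_1$ an event which depends only on its own descendants and has conditional probability at least $n^{\varepsilon-1}$. Then at least one of these events occurs with $\mathbb P^{(n)}$-probability tending to $1$.*

*Proof.* The probability that $Z_n\neq0$ and no event occurs is at most $\mathbb E_0[\exp(-n^{\varepsilon-1}|Z_{n_1}|);Z_{n_1}\ne0]$. This is $o(1/n)$ by the two theorems above. ∎

### 2.2. A Riccati equation

From now on, $1\le h<m$ are integers and $\ell$ is a real number with $|\ell-\log(m/h)|\le1$.

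**Lemma 2.2** (Mass and shape). *Let $A,\lambda>0$ and $\omega\in\mathbb R$ with $\omega\kappa\lambda<1$. Let $\theta$ be continuous at $0$ with $\theta(0)=\omega\beta$. Consider a sequence of triples $(h,m,\ell)$ with $\ell\to\infty$, and for each of them non-negative functions $w_0,\dots,w_{m-h}$ on $\mathbb Z^2$ such that:*
$$w_{k+1}=v_k+\theta(v_k)\,v_k^2\quad\text{with}\quad v_k=Pw_k,\tag{2.2}$$
$$\ell\|w_0\|_1\to\lambda,\qquad\|w_0\|_\infty\le\frac A{\ell h},\qquad\sum_x|x|^2w_0(x)\le\frac{Ah}\ell.\tag{2.3}$$

*(i) For some $C$ depending only on $A,\lambda,\omega,\beta$ and $p$, we eventually have, for all $k\le m-h$:*
$$w_k\le CP^kw_0\quad\text{and}\quad\|w_k\|_\infty\le\frac C{\ell(k+h)}.$$

*(ii) With $\lambda^*=\lambda/(1-\omega\kappa\lambda)$, we have:*
$$\ell\|w_{m-h}\|_1\to\lambda^*\quad\text{and}\quad\sup_x\big|\ell m\,w_{m-h}(x)-\lambda^*g(x/\sqrt m)\big|\to0.$$

*Proof.* Set $M_k=\|w_k\|_1=\|v_k\|_1$ and $t_k=k+h$. Let $\Lambda$ be a constant to be fixed in Step 4, on which the error terms may depend until then. Let $k^*$ be the largest $k\le m-h$ such that $\|v_i\|_\infty\le\Lambda/(\ell t_i)$ for all $i<k$.

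*Step 1: comparison with the linear equation.* For $i<k^*$ we have $w_{i+1}=(1+O(1/\ell t_i))v_i$ pointwise. Hence, for $j\le k\le k^*$:
$$w_k=\exp\Big(O\Big(\frac{1+\log(t_k/t_j)}\ell\Big)\Big)\,P^{k-j}w_j.\tag{2.4}$$
Taking $j=0$ shows that $w_k$ and $P^kw_0$ agree up to bounded factors. By (2.3), the probability measure $w_k/M_k$ thus has second moment $O(t_k)$.

*Step 2: the shape.* Fix a large integer $R$. Let $Rh\le k\le k^*$ and $j=\lfloor k/R\rfloor$, so that $k/R\le t_j\le2k/R$. By (2.4), $w_k=(1+o(1))P^{k-j}w_j$ and $M_k=(1+o(1))M_j$. The measure $w_j/M_j$ has second moment $O(k/R)$, and $g$ is even and Lipschitz. So (2.1) gives:
$$\sup_x\big|k\,w_k(x)/M_k-g(x/\sqrt k)\big|\le\varepsilon_R+o(1),\tag{2.5}$$
uniformly in $k$, where $\varepsilon_R\to0$ as $R\to\infty$. The same holds for $v_k$. Using it for each of the two factors of $v_k^2$ in turn, and increasing $\varepsilon_R$ if necessary, we get:
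$$\|v_k\|_2^2=\frac{M_k^2}k\Big(\int g^2+O(\varepsilon_R)+o(1)\Big).$$

*Step 3: the mass.* Summing (2.2) over $x$ gives $M_{k+1}-M_k=(\omega\beta+o(1))\|v_k\|_2^2$. As $M_{k+1}\sim M_k$, we get for $Rh\le k<k^*$:
$$\frac1{M_k}-\frac1{M_{k+1}}=\frac{\omega\kappa+O(\varepsilon_R)+o(1)}k.$$
For $k\le Rh\wedge k^*$, we have $M_k\sim M_0$ by (2.4). Letting $\ell$ and then $R$ go to infinity, we obtain uniformly in $k\le k^*$:
$$\frac1{\ell M_k}=\frac1\lambda-\omega\kappa\,\frac{\log(t_k/h)}\ell+o(1).\tag{2.6}$$

*Step 4: choice of $\Lambda$.* By (2.6), eventually $\ell M_k\le\Lambda_0:=1+\max(\lambda,\lambda^*)$ for all $k\le k^*$. Take $k=k^*$.

If $k\le h$, then (2.4) with $j=0$ gives $\|v_k\|_\infty\le2\|w_0\|_\infty\le4A/(\ell t_k)$. If $k>h$, then (2.4) with $j=\lfloor k/2\rfloor$ gives:
$$\|v_k\|_\infty\le2M_j\|p_{k+1-j}\|_\infty\le\frac{C_0\Lambda_0}{\ell t_k},$$
where $C_0$ depends only on $p$.

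So the choice $\Lambda=\max(4A,C_0\Lambda_0)$ forces $k^*=m-h$. Now (i) follows from (2.4), (2.3) and $\|p_k\|_\infty\le C/k$, and (ii) follows from (2.5) and (2.6). ∎

We shall apply the lemma to the functions:
$$w_k(x)=\pm\Big(\mathbb E_x\Big[\prod_y(1\pm w_0(y))^{Z_k(y)}\Big]-1\Big).\tag{2.7}$$
They satisfy $w_{k+1}=\pm(f(1\pm v_k)-1)$, which is (2.2) with $\omega=\pm1$. The minus sign only requires a finite variance. The plus sign requires an exponential moment.

### 2.3. The Feller limit

Fix $K\ge1$, and set $\varphi(x)=g(x)\mathbf 1_{\{|x|\le K\}}$ and $I=\int\varphi$. The density of a measure $\mu$ around $z$ at time scale $m$ is:
$$D_{m,z}(\mu)=\frac1m\int\varphi\Big(\frac{x-z}{\sqrt m}\Big)\mu(\mathrm dx).$$
The next statement is a version, for our setting, of the limit theorems of [9, 8, 12].

**Corollary 2.3** (Laplace transform of the density). *Let $z'\in\mathbb Z^2$ and $\zeta=D_{h,z'}(Z_{m-h})/(I\kappa\ell)$. For $\lambda>0$, as both $h$ and $\ell$ go to infinity, we have uniformly in $x$:*
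$$1-\mathbb E_x\big[\mathrm e^{-\lambda\zeta}\big]=\frac1{\kappa\ell m}\Big(\frac\lambda{1+\lambda}\,g\Big(\frac{x-z'}{\sqrt m}\Big)+o(1)\Big).$$

*Proof.* We may take $z'=0$. Use (2.7) with the minus sign and $w_0(x)=1-\exp(-\lambda\varphi(x/\sqrt h)/(I\kappa\ell h))$. Then $\ell\|w_0\|_1\to\lambda/\kappa$, and Lemma 2.2 (ii) applies. ∎

## 3. Upper bounds and large families

### 3.1. The backbone regime

**Proposition 3.1** (Upper bound). *Assume (1.2). For all $a,\varepsilon>0$, we have $\mathbb P^{(n)}(|\Theta_n(a)|>n^{1-a+\varepsilon})\to0$. In particular, for $a>1$, $\Theta_n(a)$ is empty with probability tending to $1$.*

*Proof.* Fix $\eta\in(0,1)$ with $a\eta<\varepsilon$, and set $\lambda_n=(1-\eta)/(\kappa L)$. Define $w_0=(\mathrm e^{\lambda_n}-1)\mathbf 1_{\{0\}}$ and:
$$w_{k+1}=v_k+(1+\eta)\beta v_k^2,\qquad v_k=Pw_k.$$
As $(1+\eta)(1-\eta)<1$, Lemma 2.2 applies with $h=1$ and $m=n+1$. It gives $\|w_n\|_1\le C/L$ and $\|v_k\|_\infty\le C/(L(k+1))$. For each fixed $k$, the recursion also gives $\|v_k\|_\infty\le(1+o(1))\lambda_np_*$.

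Choose $q<q_c$ with $q^2>(1-\eta^2)q_c^2$, and define $\chi_k$ for $0\le k<n$ by:
$$\sqrt{\chi_k}=\frac{1+\eta}q\log\big(n(k+1)\big).$$
For $n$ large, we claim that:
$$\|v_k\|_\infty\sqrt{\chi_k}\le q\quad\text{for all }k<n.\tag{3.1}$$
Indeed, the left-hand side is at most $C/(k+1)$, which settles all $k$ beyond a constant. For fixed $k$, it is at most $(1+o(1))(1-\eta^2)q_c^2/q$.

Let $\tilde Z$ be the process in which a particle of generation $n-k-1$ with more than $\chi_k$ children is given none. Each generation has mean size $1$, so by (1.2):
$$\mathbb P_0(\tilde Z_n\ne Z_n)\le\sum_{k<n}\mathbb P(\xi>\chi_k)\le C\sum_{k\ge0}\big(n(k+1)\big)^{-1-\eta}=o(1/n).$$

Let $v=v_k(x)$ and $\tilde\xi=\xi\mathbf 1_{\{\xi\le\chi_k\}}$. By (3.1), $v\tilde\xi\le q\sqrt\xi$. Taylor's formula gives:
$$\mathbb E\big[(1+v)^{\tilde\xi}\big]-1\le v+\frac{v^2}2\,\mathbb E\Big[\xi(\xi-1)\,\mathrm e^{\min(v\xi,\,q\sqrt\xi)}\Big].$$
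Since $v\le C/L$, the last expectation tends to $\sigma^2$ by dominated convergence, uniformly in $k$ and $x$. So the right-hand side is at most $w_{k+1}(x)$ for $n$ large.

By induction, $\mathbb E_x[\exp(\lambda_n\tilde Z_n(0))]-1\le w_n(x)$. Translation invariance then yields:
$$\sum_z\mathbb P_0\big(\tilde Z_n(z)\ge a\kappa L^2\big)\le\frac{\|w_n\|_1}{n^{a(1-\eta)}-1}\le n^{-a(1-\eta)}.$$
By Markov's inequality, $\mathbb P_0(|\Theta_n(a)|>n^{1-a+\varepsilon})=o(1/n)$. Divide by $\mathbb P_0(Z_n\neq0)$ to conclude. ∎

### 3.2. The large family regime

**Proposition 3.2** (Necessity of the moment condition). *If (1.2) fails, there is $a>1$ such that $\mathbb P^{(n)}(\Theta_n(a)\ne\emptyset)\to1$ along a subsequence.*

*Proof.* There is $q<q_c$ such that $\mathbb P(\xi\ge k)\ge\mathrm e^{-q\sqrt k}$ for infinitely many $k$. Take $q'\in(q,q_c)$ and $1<a<(q_c/q')^2$. For such $k$, set $n=\lceil\mathrm e^{q'\sqrt k}\rceil$. Then $a\kappa L^2/(p_*k)$ tends to $a(q'/q_c)^2<1$.

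By the law of large numbers, a particle of generation $n-1$ has at least $a\kappa L^2$ children on a single site with probability at least $n^{-q/q'}/2$. Lemma 2.1 gives the result. ∎

## 4. Growing the backbones

In this section we only use that $\xi$ has a finite variance.

### 4.1. One step of a backbone

**Lemma 4.1** (Price of quadratic growth). *Fix $K\ge1$, $0<u<u'$ and $\varepsilon>0$. There are $h_*$ and $\ell_*$ with the following property. If $h\ge h_*$, $\ell\ge\ell_*$, $|z'-z|\le\sqrt m/\ell$ and $D_{m,z}(\mu)\ge\kappa u^2\ell^2$, then:*
$$\mathbb P_\mu\big(D_{h,z'}(Z_{m-h})\ge I\kappa u'^2\ell^2\big)\ge\exp\big(-[(u'-u)^2+\varepsilon]\,\ell\big).$$

*Proof.* Fix $\rho>u'/u$ and $B\ge2$. Discard the particles at distance more than $K\sqrt m$ from $z$. Each remaining particle contributes at most $C/m$ to $D_{m,z}$. For $\ell$ large, we can therefore form $N=\lfloor u^2\ell/B\rfloor-1$ disjoint groups, each with density in $[B\kappa\ell,\,B\kappa\ell+C/m]$.

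Let $\zeta_i$ be the contribution of the $i$-th group to the variable $\zeta$ of Corollary 2.3. The $\zeta_i$ are independent. As $g$ is Lipschitz and bounded below on $\{|x|\le K\}$, the corollary gives:
$$\mathbb E\big[\mathrm e^{-\lambda\zeta_i}\big]\to\exp\Big(-\frac{B\lambda}{1+\lambda}\Big)$$
as $h,\ell\to\infty$, uniformly over all the data.

The limit is the Laplace transform of the Feller diffusion with $\kappa=1$ at time $1$, started from $B$. It is the sum of a Poisson number, with mean $B$, of standard exponential variables. Its density on $(0,\infty)$ is, see [1, Section 2.3]:
$$\mathrm e^{-B-y}\sum_{k\ge1}\frac{B^ky^{k-1}}{k!\,(k-1)!},$$
where $k$ is the number of surviving lines.

We keep only the backbone with $k=\lceil\rho B\rceil$ lines, and integrate over $y\in[\rho^2B,\rho^2B+1]$. By Stirling's formula, for $h$ and $\ell$ large:
$$\mathbb P(\zeta_i>\rho^2B)\ge\exp\big(-B(\rho-1)^2-C\log B\big),$$
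where $C$ depends only on $\rho$.

If this happens for every group, then $\zeta\ge N\rho^2B\ge u'^2\ell$ for $\ell$ large, which is the desired event. As $NB\le u^2\ell$, its probability is at least:
$$\exp\Big(-u^2\ell\,\Big[(\rho-1)^2+\frac{C\log B}B\Big]\Big).$$
Take $\rho$ close to $u'/u$, and then $B$ large. ∎

**Lemma 4.2** (Starting from one particle). *For every $y>0$, there are an integer $R\ge2$ and $c>0$ such that, for $h$ large:*
$$\mathbb P_0\big(D_{h,0}(Z_{(R-1)h})\ge y\big)\ge c/h.$$

*Proof.* Use Corollary 2.3 with $m=Rh$, $\ell=\log R$, $x=z'=0$ and $\lambda\in\{1,2\}$. Since $(1-\mathrm e^{-\zeta})^2=2(1-\mathrm e^{-\zeta})-(1-\mathrm e^{-2\zeta})$, we get for $R$ and $h$ large:
$$\mathbb E_0\big[(1-\mathrm e^{-\zeta})^2\big]\ge\frac{g(0)}{4\kappa\ell m}.$$
On the other hand, $\mathbb E_0[\zeta]\le C/(\ell m)$ by (2.1), and $(1-\mathrm e^{-\zeta})^2\le\eta\zeta+\mathbf 1_{\{\zeta>\eta\}}$. So $\mathbb P_0(\zeta>\eta)\ge c/(\ell m)$ for some $\eta>0$ independent of $R$. Choose $R$ with $\eta I\kappa\log R\ge y$. ∎

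### 4.2. A random tree of sites

Coarse-graining in scales is classical for logarithmically correlated fields, see [11], and so is the second moment method for percolation on trees, see [14]. Here the branching property makes the decoupling exact.

**Parameters.** Fix $a,b>0$ with $a+b<1$, and $0<\delta<\min(b,1/4)$. Set $u=\sqrt a/\delta$ and $u'=(1+\delta)u/\sqrt I$. As $K\to\infty$, we have $I\to1$ and $u'-u\to\sqrt a$. We can thus fix $K$ and $\varepsilon$ so that:
$$a_1:=(u'-u)^2+\varepsilon<1-b.$$
Given large numbers $s_0$ and $M$, set:
$$s_j=(1+\delta)^js_0,\qquad\ell_j=s_{j+1}-s_j=\delta s_j,\qquad m_j=\lceil M\mathrm e^{-s_j}\rceil.$$
Let $J$ be the last index with $m_J\ge h_*$, where $h_*\ge2$ is at least as large as in Lemma 4.1.

**A deterministic tree.** Level $T_0$ consists of one site $z_0$. For $j<J$, the children of $z\in T_j$ are the points of $z+\lceil3K\sqrt{m_{j+1}}\rceil\mathbb Z^2$ within distance $\sqrt{m_j}/\ell_j$ of $z$. Their number $n_j$ is of order $\mathrm e^{\ell_j}/\ell_j^2$. We fix $s_0$, independently of $M$, so large that $\ell_0\ge\ell_*$ and:

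- $\mathrm e^{(a_1+b)\ell_j}\le n_j\le\mathrm e^{\ell_j}$ for all $j<J$;
- the descendants of $z\in T_j$ lie within distance $2\sqrt{m_j}/\ell_j\le\sqrt{m_j}$ of $z$.

Two vertices of the same level whose last common ancestor is in $T_i$ are then at distance at least $\sqrt{m_{i+1}}$.

**A random subtree.** We define sets $G_j\subset T_j$ of retained sites. Each $z\in G_j$ owns a group $\mu_z$ of particles of generation $n-m_j$, all within distance $K\sqrt{m_j}$ of $z$, such that:
$$D_{m_j,z}(\mu_z)\ge a\kappa s_j^2.\tag{4.1}$$
Assume that such a group is given for $z_0$, and set $G_0=\{z_0\}$.

Let $z\in G_j$ and let $z'$ be a child of $z$. Its group $\mu_{z'}$ consists of the descendants of $\mu_z$ in generation $n-m_{j+1}$ which lie within distance $K\sqrt{m_{j+1}}$ of $z'$. Distinct sites of the same level get disjoint groups.

We have $a\kappa s_j^2=\kappa u^2\ell_j^2$ and $a\kappa s_{j+1}^2=I\kappa u'^2\ell_j^2$. So by Lemma 4.1, given the past, $\mu_{z'}$ satisfies (4.1) at level $j+1$ with a probability $q_{z'}$ such that:
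$$q_{z'}\ge\mathrm e^{-a_1\ell_j}\ge\pi_j:=\mathrm e^{b\ell_j}/n_j.$$
When it does, we put $z'$ in $G_{j+1}$ with probability $\pi_j/q_{z'}$, using an independent coin. Each child of a retained site is thus retained with conditional probability exactly $\pi_j$.

**Lemma 4.3** (Moments of the random subtree). *Let $j\le J$. We have $\mathbb E|G_j|=\mathrm e^{b(s_j-s_0)}$. For $i<j$, the expected number of ordered pairs of sites of $G_j$ with last common ancestor in $T_i$ is at most:*
$$\mathrm e^{\ell_i-b(s_i-s_0)}\,(\mathbb E|G_j|)^2.$$
*Consequently $\mathbb P(|G_j|\ge\frac12\mathbb E|G_j|)\ge c$, with $c>0$ independent of $j$, $M$ and the initial group.*

*Proof.* A site of $T_j$ is retained with probability $\Pi_j=\pi_0\cdots\pi_{j-1}$, which gives the mean.

Consider two sites whose last common ancestor is in $T_i$. Given the construction up to level $i+1$, their ancestors at that level own disjoint groups, which evolve independently. So both sites are retained with probability at most $\Pi_{i+1}(\Pi_j/\Pi_{i+1})^2$. There are at most $|T_j|^2/|T_i|$ such pairs, and $|T_i|\Pi_{i+1}\ge\mathrm e^{b(s_i-s_0)-\ell_i}$. This gives the bound on pairs.

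Since $\delta<b$, the series $\sum_i\mathrm e^{\ell_i-b(s_i-s_0)}$ converges. The Paley–Zygmund inequality gives the last claim. ∎

### 4.3. The lower bound

**Proposition 4.4** (Lower bound). *For $a\in(0,1)$ and $\varepsilon>0$, we have $\mathbb P^{(n)}(|\Theta_n(a)|\ge n^{1-a-\varepsilon})\to1$.*

*Proof.* Run the construction with $M=n^{1-\delta}$. By definition of $J$, we have $s_J\ge(1-2\delta)L$ for $n$ large.

For $z\in G_J$, let $Y_z$ be the number of descendants of $\mu_z$ at site $z$ in generation $n$. If $h_*$ is large enough, (2.1) and (4.1) show that its conditional mean satisfies $\bar Y_z\ge(1-\delta)a\kappa s_J^2$. Decomposing a pair of particles at their last common ancestor gives:
$$\mathbb E_x[Z_m(z)^2]=p_m(z-x)+\sigma^2\sum_{i<m}\sum_yp_i(y-x)\,p_{m-i}(z-y)^2\le Cp_m(z-x)\log m.$$
So the conditional variance of $Y_z$ is at most $CL\bar Y_z=o(\bar Y_z^2)$. By Chebyshev's inequality, $Y_z\ge(1-2\delta)a\kappa s_J^2$ with conditional probability at least $1/2$. These events are conditionally independent for $z\in G_J$.

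Together with Lemma 4.3, this shows that an initial group satisfying (4.1) makes the event
$$\big|\Theta_n\big((1-2\delta)^3a\big)\big|\ge c\,n^{(1-2\delta)b}\tag{4.2}$$
occur, through its own descendants, with probability at least $c$.

By Lemma 4.2 with $y=a\kappa s_0^2$ and $h=m_0$, a particle of generation $n-Rm_0$ produces such a group with probability at least $c/m_0\ge c\,n^{\delta-1}$. By Lemma 2.1, (4.2) holds with $\mathbb P^{(n)}$-probability tending to $1$. As $a$ and $b$ are arbitrary with $a+b<1$, and $\delta$ is arbitrarily small, the result follows. ∎

Theorems 1.1 and 1.2 follow from Propositions 3.1, 3.2 and 4.4.

## 5. Proof of Theorem 1.3

Fix $t\in(0,1)$ and $\eta\in(0,t)$. Write $m=\lfloor n^{1-t}\rfloor$ and $S(z)=S_n(z,t)$. We treat upper and lower deviations together. Let $\gamma\neq0$ be small, with sign $\pm$, and set:
$$\alpha=1-(t\pm\eta/2)\gamma,\qquad\lambda=\frac\alpha{\kappa L},\qquad\mathrm e^{\lambda'}=\mathrm e^\lambda\Big(1-\frac1{\kappa L}\Big).$$
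Notice that $\kappa L\lambda'\to\alpha-1\ne0$. We shall bound the expectation of $\exp(\lambda Z_n(z)+\gamma S(z))$.

*The last $m$ generations.* Set $W^\lambda(x)=\mathbb E_x[\mathrm e^{\lambda Z_m(0)}]-1$. Take $z=0$. A particle of generation $n-m$ at site $x$ contributes to the exponential a factor with mean $1+\tilde w(x)$, where:
$$\tilde w=\mathrm e^\gamma W^\lambda+(1-\mathrm e^\gamma)W^{\lambda'}.$$
Let $F(v)=v/(1-(1-t)v)$ and $g_m=m^{-1}g(\cdot/\sqrt m)$. Apply Lemma 2.2 with $h=1$ to (2.7), with the appropriate sign. By (ii) and Scheffé's lemma:
$$\|\kappa LW^\lambda-F(\alpha)g_m\|_1\to0\quad\text{and}\quad\|\kappa LW^{\lambda'}-F(\alpha-1)g_m\|_1\to0.$$
As $F(0)=0$, $F(1)=1/t$ and $F'(1)=1/t^2$, the positive part $w_0=\tilde w_+$ satisfies:
$$\kappa L\|w_0\|_1\to\mathrm e^\gamma F(\alpha)+(1-\mathrm e^\gamma)F(\alpha-1)=\frac1t-\frac{\eta|\gamma|}{2t^2}+O(\gamma^2).$$
We fix $\gamma$ so small that this limit belongs to $(0,1/t)$.

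*The first $n-m$ generations.* By Lemma 2.2 (i), $w_0$ also satisfies the last two bounds of (2.3) with $h=m$ and $\ell=\log(n/m)\sim tL$. So Lemma 2.2 applies once more, with $\omega=1$, and gives $\|w_{n-m}\|_1\to0$. Moreover:
$$\mathbb E_x\big[\mathrm e^{\lambda Z_n(0)+\gamma S(0)}\big]-1\le w_{n-m}(x).$$
Since $\sum_z\mathbb P_0(Z_n(z)>0)\le1$, we deduce that for $n$ large:
$$\sum_z\mathbb E_0\big[\mathrm e^{\lambda Z_n(z)+\gamma S(z)};\,Z_n(z)>0\big]\le2.$$

*Conclusion.* For $a'>0$, Markov's inequality gives:
$$\sum_z\mathbb P_0\big(z\in\Theta_n(a'),\ \pm(S(z)-atL)\ge\eta L\big)\le2\,n^{-\alpha a'-\gamma(at\pm\eta)}.$$
When $a'=a\le1$, we have $\alpha a+\gamma(at\pm\eta)\ge a+\eta|\gamma|/2$. Conditioning on survival multiplies the bound by $O(n)$.

If $a<1$, the expected number of exceptional sites in $\Theta_n(a)$ is thus $O(n^{1-a-\eta|\gamma|/2})$. By Proposition 4.4, they form a vanishing fraction of $\Theta_n(a)$.

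If $a=1$, take $a'<1$ so close to $1$ that $\alpha a'+\gamma(t\pm\eta)>1$. With probability tending to $1$, no site of $\Theta_n(a')$ is exceptional, and $\Theta_n(a')$ contains every most occupied site. ∎

## 6. Planar super-Brownian motion

### 6.1. Notations and transfer of the estimates

In this section $\Gamma$ is the identity and $\kappa=\beta/(4\pi)$. Let $H_t$ be the heat semigroup. For bounded $\phi\ge0$, we have $\mathbb E_\mu[\mathrm e^{-\langle X_t,\phi\rangle}]=\mathrm e^{-\langle\mu,U_t\rangle}$, where:
$$U_t=H_t\phi-\beta\int_0^tH_{t-s}(U_s^2)\,\mathrm ds.\tag{6.1}$$
We use the following classical facts, see [16].

- The measure $X_t$ has compact support if $X_0$ does, and the total mass $|X_t|$ is continuous in $t$.
- The measure $X_t$ is the sum of a Poisson family of clusters with intensity $\int\mu(\mathrm dx)\mathbb N_x$, where $\mathbb N_x$ is the canonical measure.
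- Take a branching random walk with bounded steps of covariance $\Gamma$ and bounded offspring of variance $2\beta$. Divide time and mass by $N$, and space by $\sqrt N$. If the initial measures converge, the rescaled process converges in law to $X$.

**Lemma 6.1** (Estimates for $X$).

*(i) For $a>0$ and $\varepsilon\in(0,1)$, there is $C$ such that, for $r$ small and all $z$:*
$$\mathbb P_\mu\big(X_1(B(z,r))\ge a\beta r^2(\log r)^2\big)\le Cr^{2a(1-\varepsilon)}.$$

*(ii) Lemma 4.1 holds for $X$, for all real $h>0$ and $m=h\mathrm e^\ell$ with $\ell\ge\ell_*$.*

*Proof.* (i) Set $\ell=\log(1/r^2)$ and $\lambda=(1-\varepsilon)/\kappa$. Apply Lemma 2.2 to (2.7) with the plus sign, $h=\lceil Nr^2\rceil$, $m=N+h$ and:
$$\log(1+w_0)=\frac\lambda{\pi r^2\ell N}\,\mathbf 1_{B(\sqrt Nz,\,\sqrt Nr)},$$
after a lattice translation. For $r$ small and $N$ large, we get $\|w_N\|_\infty\le C/N$. There are $O(N)$ initial particles, so the corresponding exponential moment is bounded by a constant. As the ball is open, Fatou's lemma gives:
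$$\mathbb E_\mu\Big[\exp\Big(\frac{\lambda X_1(B(z,r))}{\pi r^2\ell}\Big)\Big]\le C.$$
Conclude with Markov's inequality.

(ii) Approximate the restriction of $\mu$ to the closed ball of center $z$ and radius $K\sqrt m$ by configurations which satisfy the hypothesis of Lemma 4.1. This is possible by adding $o(N)$ particles. The scaling preserves $D$, and $D_{h,z'}(\nu)$ is upper semicontinuous in $(h,z',\nu)$. The Portmanteau theorem gives the result. ∎

### 6.2. Upper bounds in Theorem 1.4

Fix $\eta>0$ and set $r_k=(1+\eta)^{-k}$. A ball of radius $r\in(r_{k+1},r_k]$ is contained in a ball of radius $r_{k-1}$ centered on $\eta r_k\mathbb Z^2$. Call such a grid ball heavy if its mass is at least $a'\beta r_{k-1}^2(\log r_{k-1})^2$.

Since $X_1$ has compact support, we may restrict to a bounded region. There, by Lemma 6.1 (i), the expected number of heavy balls at level $k$ is $O(r_k^{-2+2a'(1-\varepsilon)})$.

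If $a'(1-\varepsilon)>1$, there are a.s. finitely many heavy balls. Letting $a'\downarrow1$ and $\varepsilon,\eta\downarrow0$ gives the upper bound on the supremum.

If $a'(1+\eta)^4<a<1$, every point whose $\limsup$ is at least $a\beta$ belongs to infinitely many heavy balls. These points thus form a set of dimension at most $2-2a'(1-\varepsilon)$. Letting $a'\uparrow a$ and $\varepsilon,\eta\downarrow0$ gives the bound $2-2a$.

### 6.3. Lower bounds in Theorem 1.4

Fix $a_0\in(0,1)$ and $0<b_0<1-a_0$. Let $\mathcal S$ be the set of finite measures $\nu$ such that
$$\Big\{z:\ \liminf_{r\to0}\frac{\nu(B(z,r))}{r^2(\log r)^2}\ge a_0\beta\Big\}$$
carries a probability measure with finite $2b_0$-energy. The set $\mathcal S$ is analytic, hence universally measurable.

It is enough to prove that a.s. $X_1\in\mathcal S$ on $\{X_1\ne0\}$. Frostman's lemma then gives the lower bound on the dimension. Letting $a_0\uparrow1$ gives the lower bound on the supremum.

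Choose $a>a_0$ and $b>b_0$ with $a+b<1$, and take $\delta$ small. By Lemma 6.1 (ii), we can run the construction of Section 4.2 for $X$, with $m_j=\mathrm e^{-s_j}$, $J=\infty$, $z_0=0$ and no integer parts. Groups are now restrictions of measures, and the group at level $j$ lives at time $m_0-m_j$. Lemma 4.3 is unchanged. We start from an initial group satisfying (4.1), and set:
$$\mathcal C=\bigcap_j\bigcup_{z\in G_j}\bar B\big(z,\,2\sqrt{m_j}/\ell_j\big).$$

*Step 1: the set $\mathcal C$ is large.* Let $\nu_j=(\mathbb E|G_j|)^{-1}\sum_{z\in G_j}\delta_z$. By Lemma 4.3 and the separation of the sites:
$$\mathbb E\iint\frac{\nu_j(\mathrm dz)\,\nu_j(\mathrm dz')}{(|z-z'|\vee\sqrt{m_j})^{2b_0}}\le\sum_{i\ge0}\mathrm e^{\ell_i-b(s_i-s_0)+b_0s_{i+1}}.$$
The series converges when $\delta+b_0(1+\delta)<b$. So with positive probability, for infinitely many $j$, the measure $\nu_j$ has mass at least $1/2$ and the double integral is at most a fixed constant. A weak subsequential limit is then a non-zero measure on $\mathcal C$ with finite $2b_0$-energy.

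*Step 2: the points of $\mathcal C$ are thick.* For $z\in G_j$, a test ball is a ball contained in $\bar B(z,3\sqrt{m_j}/\ell_j)$, with center in $\delta\sqrt{m_{j+2}}\,\mathbb Z^2$, whose radius is a multiple of $\delta\sqrt{m_{j+2}}$ and at least $\sqrt{m_{j+2}}/2$. There are $O((m_j/m_{j+2})^{3/2})$ test balls for each $z$, and $|T_j|\le\mathrm e^{s_j}$. So level $j$ has $O(\mathrm e^{2s_j})$ test balls in all.

Let $\phi$ be the uniform probability density on a test ball. Let $Y$ be the integral of $\phi$ against the descendants of $\mu_z$ at time $m_0$. By (4.1), its conditional mean satisfies:
$$\bar Y=\langle\mu_z,H_{m_j}\phi\rangle\ge(1-o(1))\,a\kappa s_j^2.$$
For $j$ large, we have $\int_0^{m_j}\|H_s\phi\|_\infty\,\mathrm ds\le\ell_j$. Using $U_s\le\lambda H_s\phi$ in (6.1) applied to $\lambda\phi$, we get for $\lambda>0$:
$$\mathbb E\big[\mathrm e^{-\lambda Y}\,\big|\,\mu_z\big]\le\exp\big(-\lambda\bar Y+\beta\lambda^2\ell_j\bar Y\big).$$
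Optimizing in $\lambda$, we obtain for $\delta$ small and $j$ large:
$$\mathbb P\big(Y\le(1-\delta^{1/3})\bar Y\,\big|\,\mu_z\big)\le\exp\Big(-\frac{\delta^{2/3}\bar Y}{4\beta\ell_j}\Big)\le\mathrm e^{-3s_j}.$$
By the Borel–Cantelli lemma, a.s. this happens for finitely many test balls only.

Now let $x\in\mathcal C$ and $\sqrt{m_{j+2}}\le r\le\sqrt{m_{j+1}}$, with $j$ large. The ball $B(x,r)$ contains a test ball of level $j$ with radius at least $(1-2\delta)r$. Also $s_j\ge2|\log r|/(1+\delta)^2$, and $4\pi\kappa=\beta$. Therefore:
$$\liminf_{r\to0}\frac{X_{m_0}(B(x,r))}{r^2(\log r)^2}\ge\frac{(1-\delta^{1/3})(1-2\delta)^2}{(1+\delta)^4}\,a\beta\ge a_0\beta,$$
for $\delta$ small. With Step 1, this shows that $\mathbb P_\mu(X_{m_0}\in\mathcal S)>0$ whenever $D_{m_0,0}(\mu)\ge a\kappa s_0^2$.

*Step 3: probability one.* Under $\mathbb P_\nu$ with $\nu\ne0$, the variable $D_{m_0,0}(X_1)$ is non-negative, infinitely divisible and not constant. It is therefore unbounded. By Step 2 and the Markov property, $\mathbb P_\nu(X_{1+m_0}\in\mathcal S)>0$ for all $\nu\neq0$. Hence $\mathbb N_0(X_{2+m_0}\in\mathcal S)>0$.

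The set $\mathcal S$ is invariant under translations and under the scalings $\nu\mapsto\tau\nu(\cdot/\sqrt\tau)$. So $\mathbb N_x(X_\tau\in\mathcal S)=c/\tau$ for all $x$ and $\tau>0$, with $c>0$. Since $\mathcal S$ is also stable under the addition of a measure, the cluster decomposition gives:
$$\mathbb P_\mu(X_1\notin\mathcal S\mid X_{1-\tau})\le\exp\big(-c\,|X_{1-\tau}|/\tau\big).$$
On $\{X_1\ne0\}$, we have $|X_{1-\tau}|\to|X_1|>0$ as $\tau\to0$. We conclude that $\mathbb P_\mu(X_1\notin\mathcal S,\,X_1\neq0)=0$. ∎

## Index of notation

**Branching random walk**

- $\xi$, $f$, $\sigma^2=2\beta$: offspring number, its generating function and its variance.
- $p$, $p_k$, $P$, $\Gamma$, $g$: step law, $k$-step law, transition operator, covariance and Gaussian density.
- $\kappa$, $q_c$: the constants in (1.1) and (1.2).
- $L=\log n$; $\mathbb P^{(n)}$: the law given survival to generation $n$.
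- $V_n$, $\Theta_n(a)$, $S_n(z,t)$: maximal occupancy, thick sites, and number of backbone lines.

**Multi-scale construction**

- $D_{m,z}$, $K$, $I$: local density, truncation radius, and mass of the truncated kernel.
- $s_j$, $\ell_j$, $m_j$: logarithmic times, their increments, and the remaining times.
- $T_j$, $G_j$, $\mu_z$: candidate sites, retained sites, and the group of a site.
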